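\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\K{\mathcal{K}}
\def\P{\mathcal{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ep{\varepsilon}

\begin{document}

\title[Ropelength in a Slab]{The Worst-Case Ropelength in a Slab of Height $h$ Is of Order $(n\ln n)/h$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-split link $\K$, let $L_h(\K)$ be the least length of a realization of $\K$ in a slab of height $h$ in the cubic lattice. We show that the largest value of $L_h(\K)$ among links with at most $n$ crossings has order exactly $(n\ln n)/h$, for all $1\le h\le \ln n/\ln\ln n$. In particular, every knot can be tied in two lattice layers with length $O(n\ln n)$ and has mosaic number $O(\sqrt{n\ln n})$. Both bounds are sharp for links, and no linear bound holds in slabs of height $o(\ln n)$. The upper bounds come from an embedding of plane graphs in the lattice that preserves their topology. It is built by a divide-and-conquer algorithm in which most cuts are bent slightly, so that the edges crossing them need no rerouting.
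\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The knotted molecules met in biology are seldom free to spread out. DNA in a phage capsid is both confined and highly knotted \cite{AV}, and a standard model for a confined polymer is a lattice polygon held between two parallel walls \cite{GJR}. It is therefore natural to ask how much rope a knot needs when little room is available, and how the answer changes as the walls move apart.

\begin{definition}
For an integer $h\ge1$, let $L_h(\K)$ be the least number of edges in a realization of the link type $\K$ in the slab $\Z^2\times\{0,1,\dots,h\}$ of the cubic lattice.
\end{definition}

All links in this paper are nontrivial and non-split, and knots are included. We write $Cr(\K)$ for the crossing number and $L(\K)$ for the ropelength, the least length of a realization of unit thickness in $\R^3$. A lattice link becomes a rope of unit thickness when it is doubled in size and its corners are rounded. Thus $L(\K)\le 2L_h(\K)$, and the rope lies in a slab of height $2h+2$.

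\medskip
Let $n=Cr(\K)$. The ropelength is at least of order $n^{3/4}$ \cite{BS}. The general upper bound was lowered from $O(n^2)$ \cite{CKS} to $O(n^{3/2})$ \cite{DEY}, and then by Diao, Ernst, Por and Ziegler \cite{DEPZ} to $O(n\ln^5n)$, which is still listed as the best bound in \cite{Kl}. Their embedding lies in a slab of height $O(\ln n)$. They ask whether $O(n\ln^2n)$ is enough, and whether some links need length $n\ln^pn$ with $p>0$. For abstract planar graphs of degree at most four, Leiserson \cite{Lei} and Valiant \cite{Val} found grid layouts of area $O(n\ln^2n)$, and Leighton \cite{Lt} showed that the tree of meshes needs area of order $n\ln n$. Cantarella, Kusner and Sullivan \cite{CKS} expected links modeled on that graph to need lattice length $n\ln n$.

\medskip
In this paper we determine the worst case under confinement. We prove that
\begin{equation}\label{main}
\max_{Cr(\K)\le n}L_h(\K)\ \asymp\ \frac{n\ln n}{h}\qquad\text{for }1\le h\le\frac{\ln n}{\ln\ln n},
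\end{equation}
with absolute implied constants. The upper bound holds even for the volume of a box containing the link. The lower bound holds for every $h$, and for smooth ropes as well as lattice links. So in a slab of fixed height the expectation of \cite{CKS} is correct, and the exponent $p$ of \cite{DEPZ} is exactly $1$. The case $h=1$ also gives the order $\sqrt{n\ln n}$ for the largest mosaic number of a link with at most $n$ crossings. The relation between these two invariants was asked for by Lomonaco and Kauffman \cite{LK}; the bound proved in \cite{LHLO} is $n+1$, with two exceptions. At the other end of the range we get $L(\K)=O(n\ln\ln n)$. Our results have two limits: the examples for the lower bound have many components, and for larger $h$ we determine the maximum only up to a factor $\ln\ln n$.

\medskip
The usual divide-and-conquer method \cite{Lei,Val,BL} opens a channel for the edges crossing each cut, and this is the source of the factor $\ln^2n$. We avoid most of these channels. Where the diagram looks like a piece of a grid, we bend the cuts so that each part receives the area it needs while adjacent parts stay aligned. A potential function shows that the remaining channels cost only $O(n\ln n)$. Several ingredients are borrowed. Cutting a planar graph through its circle packing goes back to \cite{MTTV}, and the stopping argument is of Calder\'on--Zygmund type. The bent cuts resemble the maps with prescribed Jacobian of Rivi\`ere and Ye \cite{RY}. The blue vertices and bands that record the topology are adapted from \cite{DEPZ}.

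\medskip
The paper is organized as follows. Section \ref{sec2} fixes the terminology and gives two routing facts. In Section \ref{sec3} we subdivide a plane graph by a tree of rectangles. In Section \ref{sec4} we show that a drawing assembled from this tree has the right topology. Section \ref{sec5} explains how the tree, and the region in which it is drawn, are divided in a balanced way. Section \ref{sec6} contains the embedding algorithm and its area analysis. The main theorems are proved in Section \ref{sec7}, and Section \ref{sec8} lists some open questions.

\section{Basic Terminology on Drawings and Collars}\label{sec2}

Throughout, $G$ is a connected plane graph with $n\ge2$ vertices and maximum degree at most four. The letters $C$ and $c$ denote positive absolute constants that may change from line to line. Rectangles have sides parallel to the axes. We write $|Q|$ for the area of $Q$ and put $\ell(Q)=|Q|^{1/2}$.

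A \emph{drawing} of $G$ is a generic map of $G$ to the plane, with a choice of the upper strand at each crossing. It determines a spatial graph. Widening the vertices and edges horizontally gives a ribbon surface around that graph.

\begin{definition}
A drawing is \emph{faithful} if an ambient isotopy carries its ribbon surface to a regular neighborhood of $G$ in the plane, matching the graphs and the upper sides.
\end{definition}

If $G$ is the projection of a link, then restoring the crossings at the vertices of a faithful drawing gives a diagram of the same link.

\begin{definition}
A drawing, or a link in space, is \emph{tame} if its part in each unit square, or unit cube, consists of a bounded number of semialgebraic arcs of bounded complexity. All bounds are absolute.
\end{definition}

\begin{lemma}\label{lattice}
After magnification by a constant, a tame drawing can be moved by a plane isotopy onto the edges of $\Z^2$, with its vertices and crossings at lattice points. Likewise, a tame link can be moved onto the edges of $\Z^3$. Points are moved a bounded distance.
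\end{lemma}

\begin{proof}
Put the unit grid in general position. On each side of a square, or face of a cube, move the intersection points linearly to standard positions, keeping their order in one coordinate. Each square or cube then contains one of finitely many pictures, up to isotopy fixing its boundary. Each of these pictures can be realized on a sufficiently fine lattice.
\end{proof}

A link diagram in $\Z^2$ lifts to $\Z^2\times\{0,1\}$ after magnification by three, since each overpass can then be raised by one unit.

A \emph{band} is a family of parallel strands drawn side by side without twisting. A \emph{gate} is a segment at which arcs arrive from one side and continue as a band on the other side. A \emph{port} is an interval on the boundary of a region at which the strands of a band end, at unit spacing. A \emph{collar of width $d\ge1$} is the image of a flat annulus $(\R/p\Z)\times[0,d]$, $p\ge d$, under a $C$-bi-Lipschitz semialgebraic map of bounded complexity.

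\begin{lemma}\label{route}
Each of the following can be drawn tamely in a collar of width $Cb$.

\smallskip\noindent
{\rm(i)} Take at most $b$ points on one boundary circle, pairwise at least $1$ apart. Join them by disjoint arcs to a gate, in their cyclic order starting from a prescribed gap. Then lead the band from the gate to a prescribed port on the other boundary circle.

\smallskip\noindent
{\rm(ii)} Take squares of total side at most $b$, containing tame drawings from which bands leave through the top sides. Take also ports in two intervals of the inner circle, of total length at most $b$. Place the squares in the collar, and join prescribed pairs of band ends having equally many strands. Lead the other ends to consecutive ports in a prescribed arc of length $Cb$ of the outer circle.

\smallskip
Bands cross other strands transversally and do not pass over gates.
\end{lemma}

\begin{proof}
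Work in the flat annulus. For (i), cut it at the gap and number the points from there. Send the $j$th point radially to depth $j$, and then along the annulus towards the gap. These arcs are disjoint and end on a radial segment. The band continues at a greater depth to its port.

For (ii), put the squares in a row in the inner half. Choose their positions and the outer ports so that the squares and all ports occupy disjoint angular ranges. Give each band its own circular track in the outer half, and connect it radially to its two ends.
\end{proof}

\section{Subdivisions of Plane Graphs by Rectangles}\label{sec3}

We first put $G$ in a position where the local size of its edges varies slowly. We use two known results. By Koebe's theorem \cite{Ko}, a simple plane triangulation is the tangency graph of a packing of discs. By the ring lemma \cite{RS}, if a disc is surrounded by $k$ discs in such a packing, then their radii are at least $c_k$ times its radius, where $c_k>0$ depends only on $k$.

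\begin{lemma}\label{size}
After a plane isotopy, $G$ is a polygonal graph in the interior of a square $Q_0$, and there is a positive $1$-Lipschitz function $r$ with the following properties. We have $\int_{Q_0}r^{-2}\le Cn$. The disc of radius $r(z)/2$ about any point $z$ meets at most $C$ segments of $G$. Finally, $r\le C\ell(Q_0)$ on $Q_0$ and $r\ge c\ell(Q_0)$ on $\partial Q_0$.
\end{lemma}

\begin{proof}
Subdivide each edge twice. In each face insert a new cycle as long as the boundary walk, join it to that walk by a zigzag, and triangulate the new polygon by a zigzag. This gives a simple triangulation with $O(n)$ vertices and bounded degrees.

Surround it temporarily by one more triangle, adding six edges, so that all its vertices are interior, and take a disc packing. By the ring lemma, adjacent old vertices have comparable radii $r_v$. Joining the centers therefore triangulates a triangle $\Theta$, with all angles at least $c$.

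Put $r(z)=\min_v(r_v+|z-v|)$, taken over the old vertices. By the angle bound, $r$ is comparable on each triangle to the diameter of that triangle. The sides of $\Theta$ are edges, so $r\ge c\operatorname{diam}\Theta$ outside $\Theta$. All the claims follow, with $Q_0$ a square of side $3\operatorname{diam}\Theta$ centered in $\Theta$.
\end{proof}

\begin{theorem}\label{tree}
There is a finite binary tree of rectangles with root $Q_0$, and a number $\lambda(Q)>0$ for each node $Q$, such that with $w(Q)=\lambda(Q)\ell(Q)$ the following hold.

\smallskip\noindent
{\rm(R1)} The children of a node are obtained by one cut, and each has at least a third of its area. All aspect ratios are at most $3$. The sides and corners are in general position with respect to $G$.

\smallskip\noindent
{\rm(R2)} If nodes $Q,Q'$ with disjoint interiors meet in a segment, then its length is at least $c\min(\ell(Q),\ell(Q'))$.

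\smallskip\noindent
{\rm(R3)} If $Q'$ is a descendant of $Q$, then $\lambda(Q')=\lambda(Q)$ or $\lambda(Q')\ge2\lambda(Q)$.

\smallskip\noindent
{\rm(R4)} Always $w(Q)\ge1$, and $G$ crosses $\partial Q$ and the cut of $Q$ at most $Cw(Q)$ times. A leaf has $w(Q)^2<3$ and meets at most $C$ segments of $G$.

\smallskip\noindent
{\rm(R5)} The sum of $w(Q)^2$ over the leaves is at most $Cn$.
\end{theorem}

\begin{proof}
Let $\rho=1/r$ on $Q_0$ and $\rho=0$ outside. Let $M_1$, $M_2$ and $M$ be the uncentered Hardy--Littlewood maximal operators along horizontal lines, along vertical lines, and in the plane. They are bounded on $L^2$ \cite{St}. Hence $g=M(M_1\rho+M_2\rho)$ satisfies $\int g^2\le Cn$.

Below, $t$ ranges over the powers of two. Let $m_t(x,y)$ be the length of the component of $\{x':M_1\rho(x',y)>t\}$ containing $x$, or zero if there is none.

We first build an infinite tree. At each step we cut an uncut rectangle $P=J\times J'$ of largest area, across its longer side. Suppose that the cut is horizontal; the other case is symmetric. Put
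\[
X_P(y)=\sum_tt^2\int_Jm_t(x,y)\,\mathbf 1\{m_t(x,y)\le\ell(P)\}\,dx .
\]
Let $3J$ be the concentric interval three times as long as $J$. Choose the height $y_P$ of the cut in the middle third of $J'$, in general position, so that

\smallskip\noindent
(a) $\int_{3J}M_1\rho(x,y_P)\,dx\le C\ell(P)\inf_Pg$;

\noindent
(b) $X_P(y_P)\le C\ell(P)^{-1}\int_{J'}X_P(y)\,dy$;

\noindent
(c) the ends of the cut are at least $c\ell(P)$ away from all earlier corners.

\smallskip\noindent
By Markov's inequality, (a) and (b) each exclude at most a quarter of the available heights. All current rectangles have area at least $|P|/3$, so only $C$ corners lie near $P$, and (c) excludes at most another quarter. This gives (R1). It also gives (R2), because the ends of the common segment are corners created in cutting ancestors of $Q$ or $Q'$, or are corners of $Q_0$.

The rectangles containing a given point shrink geometrically. Hence (b) implies
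\begin{equation}\label{sumX}
\sum_PX_P(y_P)\le C\sum_tt^2\,|\{M_1\rho>t\}|\le Cn ,
\end{equation}
and similarly for the vertical cuts.

Let $\lambda_0(Q)$ be the largest of the averages of $\rho$ over the four sides of $Q$ and over its cut. Put $\lambda^*(z)=\sup_{Q\ni z}\lambda_0(Q)$. We claim that $\int(\lambda^*)^2\le Cn$.

Suppose that $z\in Q$, and that $\rho$ has average greater than $t$ on a side or the cut $I$ of $Q$. If $I\subset\partial Q_0$, then $t\le C/\ell(Q_0)$. Otherwise $I$ lies on the cut of some $P\supseteq Q$, say a horizontal one. It then lies in one component $U$ of $\{M_1\rho(\cdot,y_P)>t\}$.

If $U$ is longer than $\ell(P)$, then it covers a fixed fraction of $3J$, so $t\le Cg(z)$ by (a). If not, then $z$ is within distance $C|U\cap J|$ of the segment $(U\cap J)\times\{y_P\}$. The set of such points has area at most $C\int_{U\cap J}m_t\,dx$. Multiplying by $t^2$ and summing over $U$, $P$ and $t$, we obtain
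\[
\sum_tt^2|\{\lambda^*>t\}|\le C\Big(1+\int g^2+\sum_PX_P(y_P)\Big).
\]
By (\ref{sumX}) this proves the claim.

Let $\lambda(Q)$ be the least power of two that is at least $\lambda_0(P)$ for all $P\supseteq Q$. Truncate the tree at the first nodes with $\lambda(Q)\ell(Q)<c_0$, where $c_0$ is a small constant. The root is not such a node, and the truncated tree is finite because $\rho$ is bounded. A leaf has a boundary point $z$ with $r(z)\ge\ell(Q)/c_0$, so it meets at most $C$ segments of $G$. By Lemma \ref{size}, $G$ crosses any side or cut $I$ at most $C(1+\int_I\rho)$ times. Multiplying $\lambda$ by $\sqrt3/c_0$ now gives (R3) and (R4), and the claim gives (R5).
\end{proof}

The \emph{mass} $\mu(Q)$ of a node is the sum of $w^2$ over the leaves below it. By (R3) we have $w(Q)^2\le\mu(Q)$, and by (R5) we have $\mu(Q_0)\le Cn$.

\section{Plates, Bands and the Verification of Topology Preservation}\label{sec4}

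A \emph{plate} is either a single leaf or a connected set of non-leaf nodes of the tree. In the second case, its \emph{terminals} are the children of its nodes that do not belong to it. They tile the top node of the plate, which we call its root.

The \emph{graph of a plate} is obtained from $G$ on the sphere by collapsing to a point the outside of the root, and a slightly shrunken copy of each terminal. As in \cite{DEPZ}, the new vertices are called blue. Isolated blue vertices are discarded. The graph is a quotient of $G$, so it is connected or empty.

Suppose that the nodes are partitioned into plates. If $Q$ is the root of one plate and a terminal of another, then the points of $G\cap\partial Q$ index the edges at a blue vertex in each of the two graphs. We order these points counterclockwise from the lower left corner of $Q$. To \emph{draw a plate} is to draw its graph without crossings, with the correct cyclic orders, and with each blue vertex replaced by a gate at which this ordering is used. The cyclic orders at two corresponding blue vertices are opposite. Hence an untwisted band between their gates joins corresponding edges.

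\begin{lemma}\label{faithful}
Suppose that the plates of a partition are drawn disjointly, and that corresponding gates are joined by bands. Suppose that the bands pass over the plates, avoid the other gates, and cross one another transversally. Then the resulting drawing of $G$ is faithful.
\end{lemma}

\begin{proof}
For each nonempty plate, take a thin neighborhood of its drawing and fill in the bounded complementary regions. The resulting discs are disjoint or nested, and no disc covers a gate of a larger disc. Raise nested discs to successively higher levels, and thicken each downwards to a thin ball.

Let each band rise from its gates and run above all these balls. Thickened downwards, it is a $1$-handle joining two of them. The balls and handles form a tree, so their union is a ball.

The ribbon surface of the drawing lies on the boundary of this ball, with its upper side facing outwards, and its vertices have the cyclic orders of $G$. An embedding of a connected graph in an oriented sphere is determined by these cyclic orders. By Alexander's theorem the ball is ambient isotopic to a round one, and the lemma follows.
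\end{proof}

\begin{lemma}\label{onenode}
A plate with a single node $Q$ can be drawn tamely in a square of side $Cw(Q)$, with bands leading from its gates to the top side.
\end{lemma}

\begin{proof}
For a leaf there are only finitely many cases. Otherwise the edges form seven parallel families, one for each side of a child, arranged in one of two fixed patterns. Each family has at most $Cw(Q)$ edges. Take a fixed drawing of the pattern and magnify it by $Cw(Q)$.
\end{proof}

\section{Balanced Subdivisions of Branches and Cells}\label{sec5}

Fix $\eta=10^{-5}$ and $\alpha=10/\eta$.

\subsection{Branches.}
A \emph{branch} $B$ consists of a node $Q$, its root, and all descendants of $Q$, except possibly a proper descendant $H$ and everything below $H$. We call $H$ the \emph{hole}. Define
\[
\mu(B)=\mu(Q)-\mu(H),\qquad w(B)=w(Q),\qquad \Lambda(B)=\lambda(Q)^2|Q\setminus H| ,
\]
where the terms involving $H$ are omitted if there is no hole. Then $\Lambda(B)\le\mu(B)$. Every node $y$ of $B$ is a leaf or has a child whose whole subtree lies in $B$, so $w(y)^2\le3\mu(B)$.

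If $B$ has no hole, put
\[
\beta(B)=w(Q),\qquad P(B)=w(Q)\sqrt{\mu(B)},\qquad \Delta(B)=\frac{\mu(Q_1)}{\mu(Q)}-\frac{|Q_1|}{|Q|},
\]
where $Q_1$ is the first child of $Q$; for a leaf put $\Delta=0$. If $B$ has a hole with parent $H^+$, put
\[
\beta(B)=w(Q)+w(H^+),\qquad P(B)=20\,w(Q)\sqrt{\mu(B)},\qquad\Delta(B)=1 .
\]
In both cases the bands leaving $B$ have at most $C\beta(B)$ strands, and $\beta(B)\le4\sqrt{\mu(B)}$. We will use the elementary inequality
\begin{equation}\label{hell}
\sqrt{tp}+\sqrt{(1-t)(1-p)}\le1-\tfrac12(p-t)^2\qquad(0\le t,p\le1).
\end{equation}

\begin{lemma}\label{split}
Let $B$ be a branch with root $Q$ and mass $m\ge5$, and put $w=w(B)$. We can remove one or two non-leaf nodes so that at most five branches $B_i$ remain, each of mass at most $(1-\eta)m$. The number $d=\sum\Lambda(B_i)-\Lambda(B)$ lies in $[0,m]$, and the following hold.

\smallskip\noindent
{\rm(i)} Each removed node $y$ has $w(y)\le w+2\sqrt d$. Also $\sum\beta(B_i)\le\beta(B)+C(w+\sqrt d)$.

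\smallskip\noindent
{\rm(ii)} $\sum P(B_i)\le P(B)-\frac1{10}\Delta(B)^2w\sqrt m+C\sqrt{dm}$.

\smallskip\noindent
{\rm(iii)} If $|\Delta(B)|\le1/4$, then only $Q$ is removed, and $\beta(B_i)\le\sqrt{2/3}\,w+2\sqrt d$.
\end{lemma}

\begin{proof}
Let $z$ be the lowest node whose subtree in $B$ has mass greater than $(1-\eta)m$. It is not a leaf. Remove $z$, and if there is a hole $H$, remove also the lowest common ancestor of $z$ and $H$. The remaining components are branches. At most two lie below $z$, and at most one of these has a hole. There are at most three others, of total mass less than $\eta m$.

Let $y$ be a removed node or the root of some $B_i$. If $\lambda(y)\ne\lambda(Q)$, then $\lambda(y)\ge2\lambda(Q)$. The set $y\setminus H$ has area at least $|y|/3$, and it is covered by new branches whose roots have $\lambda\ge\lambda(y)$. Hence $d\ge w(y)^2/4$. In all cases, therefore,
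\[
w(y)\le\lambda(Q)\ell(y)+2\sqrt d .
\]
This gives (i), since a new hole $y$ has $w(y^+)\le\sqrt3\,w(y)$. It also gives (iii), since in that case each child of $Q$ has mass at most $11m/12$.

For (ii) we may replace each $w(B_i)$ by $\lambda(Q)\ell(\text{root of }B_i)$, at a cost of $C\sqrt{dm}$. If $B$ has a hole, then by the Cauchy--Schwarz inequality the sum is at most
\[
\big(20\sqrt{3\eta}+20\sqrt{2/3}+1\big)w\sqrt m\le19\,w\sqrt m .
\]
If $B$ has no hole and $z\ne Q$, the sum is at most $(20\sqrt\eta+\sqrt{2/3})w\sqrt m\le0.9\,w\sqrt m$. If $B$ has no hole and $z=Q$, apply (\ref{hell}).
\end{proof}

\subsection{Cells and straight cuts.}
We now describe the regions in which branches are drawn.

\begin{definition}
A \emph{cell} $D$ is a region with four sides. Its top and bottom are graphs of polynomials of degree at most two in $x$, and its left and right sides are such graphs in $y$. Their slopes are at most $\eta^3$ in absolute value. The aspect ratio of the bounding rectangle is at most $20\alpha$.

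Some sides are \emph{marked}. Unmarked sides are parallel to the axes. If the aspect ratio exceeds $\alpha$, then both long sides are marked. We write $e(D)$ for the total length of the marked sides.
\end{definition}

Let $D$ have area $a$. To \emph{trim} $D$ by $b$, where $1\le b\le c\sqrt a$, is to translate each side inwards by $b$. The part removed is a collar of width $b$ and area at most $Cb\sqrt a$.

\begin{lemma}\label{straight}
Trim a cell $D$, and cut the result by an unmarked segment perpendicular to its longer direction, so that each part has at least the fraction $\eta/4$ of the area. Then the parts $D_1,D_2$ are cells, and $e(D_1)+e(D_2)\le e(D)$.
\end{lemma}

\begin{proof}
Up to relative errors much smaller than $\eta$, we are cutting a rectangle. If a part has the same long direction as $D$, then its aspect ratio is smaller than that of $D$, and its long sides are translates of subarcs of those of $D$. Otherwise its aspect ratio is at most $5/\eta<\alpha$. The inequality for $e$ is clear.
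\end{proof}

\subsection{Bent cuts.}
Let $\P$ be the space of polynomial maps $u=(u_1,u_2)$ of the plane such that $u_1$ has degree at most one in $x$ and two in $y$, and $u_2$ has degree at most two in $x$ and one in $y$. If $Du$ is small on a rectangle $Q$, then $\mathrm{id}+u$ maps $Q$ onto a region with parabolic sides.

The next lemma divides such a region in a prescribed ratio without changing the parametrization of its boundary. The point is that the cost is only quadratic in the imbalance $\xi$.

\begin{lemma}\label{bent}
There are $\ep_0>0$ and a function $E(Q,u)$, quadratic in $u\in\P$ and comparable to $|Q|\sup_Q|Du|^2$, with the following property. Let $Q$ be a node with children $Q_1,Q_2$, and put $t=|Q_1|/|Q|$. Suppose that $\sup_Q|Du|\le\ep_0$ and $|\xi|\le\ep_0$.

Then there is a continuous map $u'$ on $Q$, depending continuously on $\xi$, which equals $u$ on $\partial Q$ and belongs to $\P$ on each child. The image of $Q_1$ under $\mathrm{id}+u'$ has the fraction $t+\xi$ of the area of the image of $Q$. Moreover $|Du'|\le C(\sup_Q|Du|+|\xi|)$ and
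\[
E(Q_1,u')+E(Q_2,u')\le E(Q,u)+C\xi^2|Q| .
\]
\end{lemma}

\begin{proof}
The function $p=\partial_xu_1$ depends only on $y$, and $q=\partial_yu_2$ depends only on $x$. With bars denoting means over $Q$, put
\[
E_0=\int_Q|Du|^2,\qquad E_1=|Q|\int_Q|D^2u|^2,\qquad E_2=\int_Q(p-\bar p)^2+(q-\bar q)^2 .
\]
We will take $E=E_0+a_1E_1+a_2E_2$. This is comparable to $|Q|\sup|Du|^2$, because $\P$ has finite dimension and the aspect ratios are bounded.

By scaling and symmetry, assume that $Q=[0,1/b]\times[0,b]$ and that the cut is vertical. Let $f$ be constant on each child and positive on $Q_1$, with $\int_Qf=0$ and $\int_Qf^2=1$. Put $\phi(x)=\int_0^xf$ and $g(y)=6y(b-y)/b^2$. Then $g$ has mean $1$ and variance $1/5$. Set
\[
u'=u+\tau\,(\phi(x)g(y),\,0).
\]

Let $J(u)=\det(I+Du)$. Since $u'=u$ on $\partial Q$, the total area $a=\int_QJ(u')$ does not depend on $\tau$. The required division of area is expressed by
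\[
\int_QJ(u')f=\frac{a\,\xi}{\sqrt{t(1-t)}} .
\]
Here $J(u')=J(u)+\tau\big(fg(1+q)-\phi g'\partial_xu_2\big)$. So the left side is an affine function of $\tau$ with slope $1+O(\ep_0)$, and the equation determines $\tau$.

Now $J(u)=1+p+q+\det Du$, and $\int pf=0$. The oscillation of $Du$ is at most $C\sqrt{E_1}$. Writing $\gamma=\int qf$, we get $\int J(u)f=\gamma+O(\ep_0\sqrt{E_1})$. Thus
\begin{equation}\label{tau}
\tau^2\le2\gamma^2+C(\xi^2+\ep_0^2E_1),
\end{equation}
which gives the bound on $Du'$.

Let $E_i'$ be the sum of the functionals $E_i$ of $u'$ over the two children. The derivative of $u'-u$ has mean zero, and each child has area at most $2/3$. Therefore
\[
E_0'\le E_0+C(E_1+\tau^2),\qquad E_1'\le\tfrac34E_1+C\tau^2 .
\]
The function $q$ is unchanged, and passing to the children lowers its contribution to $E_2$ by $\gamma^2$. The function $p$ becomes $p+\tau f(x)g(y)$, and $f(x)(g(y)-1)$ is orthogonal to every function of $y$. Using (\ref{tau}), we find
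\[
E_2'=E_2-\gamma^2+\tfrac15\tau^2\le E_2-\tfrac3{10}\tau^2+C(\xi^2+\ep_0^2E_1).
\]
Choose $a_1$ large enough to absorb the term $CE_1$ in the bound for $E_0'$, with room to spare. Then choose $a_2$ to absorb all the terms in $\tau^2$. Finally choose $\ep_0$ so small that $a_2C\ep_0^2E_1$ is absorbed as well.
\end{proof}

\section{The Embedding Algorithm and Its Area Analysis}\label{sec6}

We use constants chosen in the following order: a small $\ep$, then large $k_1$, $k_2$, $k_3$, $k_4$ and $A$, each large in terms of the earlier ones. In the estimates below, $C$ and $c$ do not depend on them. Fix a parameter $L\ge\ep^{-2}$, which will be of order $\ln n$.

A \emph{cluster} $X$ is a nonempty set of disjoint, nonadjacent branches, such that $\ln\mu(X)\le L$ and the number of branches is at most $1+(4/\eta)(L-\ln\mu(X))$. Here $\mu$, $\Lambda$, $\beta$ and $P$ are extended to clusters by addition. A cluster is \emph{simple} if it is one branch without a hole. Put
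\[
s=\sqrt{L\mu},\qquad M=L(2\mu-\Lambda)+\mu\ln\mu .
\]
Then $s^2\le M\le3s^2$ and $\sqrt LP\le20s^2$. A cluster has at most $CL$ branches, so the Cauchy--Schwarz inequality gives $\beta\le Cs$.

Let $\chi=1$ if $X$ is not simple, let $\chi'=1$ if $X$ is simple and $|\Delta|>\ep$, and let these numbers be zero otherwise. The \emph{area required} by $X$ in a cell $D$ is
\begin{equation}\label{req}
R(X,D)=A^2M+k_1A\beta s\chi+k_2\beta e(D)+k_4A\Big(\sqrt LP-\frac{\ep^2}{20}\beta s\chi'\Big).
\end{equation}
The first term is the main one. The other three hold area in reserve for future collars.

To \emph{draw $X$ in $D$} is to partition its nodes into plates, and to draw these plates and the bands between them in $D$, as in Lemma \ref{faithful}. The bands belonging to the roots and holes of $X$ must end at consecutive ports on a prescribed side of $D$.

\begin{proposition}\label{induction}
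If the cell $D$ has area at least $R(X,D)$, then $X$ can be drawn tamely in $D$, for any choice of the prescribed side. Each vertex of $G$ in the drawing has its own square of side $\sqrt L$, which contains no crossings and meets only the edges at that vertex.
\end{proposition}

\begin{proof}
We use induction on $\mu=\mu(X)$. If $\mu<10$, then $X$ has a bounded number of nodes. Draw it in a bounded square, magnify by $C\sqrt L$, and bring the outgoing strands together at the ports. Area $A^2s^2/2$ is enough for this. All leaves will be drawn in this way, which gives the last assertion.

Now let $\mu\ge10$. Shrink $D$ towards its center until its area equals $R(X,D)$. The ports can later be extended to the original side by parallel segments. Since $A$ is large, the area of $D$ is now between $A^2s^2$ and $4A^2s^2$.

We use bent cuts if $X$ is simple, $|\Delta|\le\ep$ and $D$ has no marked side. In all other cases we use a straight cut.

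\medskip\noindent
\textbf{A straight cut.}
If no branch has mass greater than $2\mu/3$, divide the branches into two sets $X_1,X_2$, each of mass at least $\mu/3$, and put $d=0$.

Otherwise apply Lemma \ref{split} to the heaviest branch $B$, and put $w=w(B)\le\beta$. Afterwards no branch has mass greater than $(1-\eta)\mu$. So the branches can be divided into sets $X_1,X_2$, each of mass at least $\eta\mu$. If $|\Delta(B)|\le\ep$, we let $X_1$ consist of just one of the two new branches.

The number of branches rises by at most four, and $\ln\mu$ falls by at least $\eta$. Hence $X_1$ and $X_2$ are clusters. We use subscripts for their parameters.

Trim $D$ by $C(\beta+\sqrt d)$ and make a straight cut, producing $D_1$ and $D_2$. By the intermediate value theorem, we can place the cut so that the areas are proportional to the numbers $R_i=R(X_i,D_i)$. These lie between $A^2s_i^2$ and $4A^2s_i^2$, so Lemma \ref{straight} applies. We claim that
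\begin{equation}\label{gain}
R(X,D)-R_1-R_2\ge CA(\beta+\sqrt d)s ,
\end{equation}
where the right side is the bound for the area of the collar.

Granting this, draw $X_i$ in $D_i$ by induction, with its ports on the side opposite the cut. Then draw the removed nodes and all the connections in the collar, using Lemmas \ref{onenode} and \ref{route}(ii). This completes the drawing of $X$.

To prove (\ref{gain}), note first that
\[
M-M_1-M_2\ge Ld+c\mu\ge cs\sqrt d .
\]
All the terms involving $\sqrt d$, in (\ref{gain}) and in the estimates of Lemma \ref{split}, contribute at most $Ck_4As\sqrt d$. They are absorbed by the decrease of $A^2M$, and we omit them from now on. It remains to gain $CA\beta s$ from the last three terms of (\ref{req}). We use $s_i\le\sqrt{1-\eta}\,s$ and $e(D_1)+e(D_2)\le e(D)\le CAs$.

\smallskip
\emph{Case 1: no branch was split.} Then $X$ is not simple, and $\beta_1+\beta_2=\beta$. The $k_1$ term decreases by at least $ck_1A\beta s$, and the other two terms do not increase.

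\smallskip
\emph{Case 2: $|\Delta(B)|>\ep$.} By Lemma \ref{split}(ii), the $k_4$ term decreases by at least $ck_4\ep^2Aws$. This remains true when $\chi'=1$, because then $\mu(B)=\mu$ and $\beta=w$. Since $\beta_1+\beta_2\le\beta+Cw$, the $k_2$ term increases by at most $Ck_2Aws$. The $k_1$ term decreases by at least $ck_1A\beta s-Ck_1Aws$; for simple $X$ this holds because $\beta=w$. For large $k_4$ the net gain is at least $ck_1A\beta s$.

\smallskip
\emph{Case 3: $|\Delta(B)|\le\ep$.} The $k_4$ term does not increase, $X_1$ is simple, and $\beta_1,\beta_2\le\beta$. If $X$ is not simple, then the $k_1$ term decreases by at least $ck_1A\beta s$, and the $k_2$ term does not increase. If $X$ is simple, then so is $X_2$, and $\beta_i\le\sqrt{2/3}\,\beta$. In this case $D$ has a marked side, so $e(D)\ge cAs$. The $k_2$ term therefore decreases by at least $ck_2A\beta s$.

\smallskip
This proves (\ref{gain}).

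\medskip\noindent
\textbf{Bent cuts.}
Now $X$ is the whole subtree at a node $Q^*$, and $D$ is a rectangle of aspect ratio at most $\alpha$ and area $A^2M+k_4Aws$, where $w=w(Q^*)$. We will draw one large plate with root $Q^*$.

Trim $D$ by $Cw$. This costs area at most $k_0Aws$, where $k_0$ is an absolute constant. Let $T$ be the affine map with positive diagonal linear part that takes $Q^*$ onto the trimmed rectangle. Let $\sigma^2$ be its determinant, and put $\lambda=\lambda(Q^*)$. Note that $\sigma\ge cA\lambda$.

Going down the tree, we assign to nodes $Q$ a map $u\in\P$ and the region $\Phi(Q)$, where $\Phi=T\circ(\mathrm{id}+u)$. We start with $u=0$ on $Q^*$. From now on $\mu$, $s$, $w$ and $\Delta$ refer to the subtree at $Q$. Let $a$ be the area of $\Phi(Q)$, let $\bar w=\lambda\ell(Q)\le w$, and put
\[
R^*(Q,u)=A^2\big(L(2\mu-\bar w^2)+\mu\ln\mu\big)+(k_4-k_0)A\bar ws+k_3\lambda\sigma E(Q,u).
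\]
At $Q^*$ we have $a\ge R^*$. Below $Q^*$ we will maintain
\begin{equation}\label{inv}
a\ge R^*+A\mu,\qquad\sup_Q|Du|\le C\ep .
\end{equation}
In particular $a\asymp\sigma^2|Q|$ and $a\ge A^2s^2$. We declare $Q$ to be a terminal as soon as one of the following holds:
\[
\mu<10,\qquad a>8A^2s^2,\qquad\lambda(Q)>\lambda,\qquad|\Delta|>\ep,\qquad\sup_Q|Du|>\ep .
\]
None of these holds at $Q^*$.

\smallskip
\emph{Passing to the children.} Suppose that $Q$ is not a terminal. Then $\bar w=w$ and $\lambda\sigma|Q|\asymp Aws$. Apply Lemma \ref{bent} with parameter $\xi$, and put $R_i=R^*(Q_i,u')+A\mu_i$.

Let $t_i=|Q_i|/|Q|$. We have $\bar w_i^2=t_iw^2$, $\mu_i=(t_i\pm\Delta)\mu$ and $w\le s/\sqrt L$. Hence, uniformly for $|\xi|\le\ep_0$,
\[
R_i=t_iA^2M+O\big(A^2s^2(|\Delta|+L^{-1/2})\big).
\]
By the intermediate value theorem there is a $\xi$ with $t_1+\xi=R_1/(R_1+R_2)$, and it satisfies
\[
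|\xi|\le C(|\Delta|+L^{-1/2})\le C\ep .
\]
For this $\xi$, inequality (\ref{hell}) and Lemma \ref{bent} give
\[
R^*(Q,u)-R_1-R_2\ge(cA^2-A)\mu+\tfrac12(k_4-k_0)Aws\Delta^2-Ck_3Aws\big(\Delta^2+L^{-1}\big).
\]
The right side is nonnegative, because $ws/L\le\mu$. The areas of the two new regions are proportional to $R_1$ and $R_2$, so (\ref{inv}) holds at both children.

\smallskip
\emph{The terminals.} Let $Q$ be a terminal. Trim $\Phi(Q)$ by $C\bar w$, mark all four sides, and call the result $D_Q$. Its slopes are at most $C\ep\le\eta^3$. The trimmed rectangle had aspect ratio at most $2\alpha$, and $Q^*$ and $Q$ have aspect ratios at most $3$. So $D_Q$ has aspect ratio at most $20\alpha$, and it is a cell.

We show that the subtree at $Q$ can be drawn in $D_Q$. If $\mu<10$, this follows from $a\ge A^2s^2$. Otherwise we use induction. The collar and the $k_2$ term together cost at most $Ck_2w\sqrt a$, so it suffices to show that
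\begin{equation}\label{stop}
a-Ck_2w\sqrt a\ \ge\ A^2M+k_4Aws\Big(1-\frac{\ep^2}{20}\chi'\Big).
\end{equation}
This is clear if $a>8A^2s^2$, so assume that $\sqrt a\le3As$.

If $\lambda(Q)>\lambda$, then $w^2-\bar w^2\ge\frac34w^2$. By (\ref{inv}), the left side of (\ref{stop}) exceeds the right side by at least
\[
\tfrac34A^2Lw^2+A\mu-Ck_4Aws\ \ge\ (A^{3/2}-Ck_4A)ws\ \ge\ 0 .
\]
If $\lambda(Q)=\lambda$, we must find an additional area $(k_0+Ck_2)Aws$. When $|\Delta|>\ep$, it is supplied by the term $k_4\ep^2Aws/20$. When $\sup|Du|>\ep$, it is supplied by the term $k_3\lambda\sigma E\ge ck_3\ep^2Aws$. This proves (\ref{stop}).

\smallskip
\emph{Drawing the plate.} The maps $\Phi$ on the terminals fit together continuously, since each step preserves the values on the boundary. They form a bi-Lipschitz homeomorphism from $Q^*$ onto the trimmed rectangle.

Let $I$ be the common segment of two adjacent terminals, or a side of a terminal on $\partial Q^*$. Let $\ell$ be the smaller of the sizes $\ell(Q)$ of the terminals involved. By (R4), applied to the parent of the smaller terminal, $G$ crosses $I$ at most $C\lambda\ell$ times. By (R2), $\Phi(I)$ has length at least $c\sigma\ell\ge cA\lambda\ell$. We can therefore space these crossing points along $\Phi(I)$, in their given order, at least one unit from each other and from the ends.

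The same points are used from both sides of $\Phi(I)$. In the collar of each terminal, apply Lemma \ref{route}(i) to join the points to a gate, and the gate to the port of $D_Q$. In the outer collar, join the points on the image of $\partial Q^*$ to a gate, and that gate to a port on the prescribed side of $D$. This draws the plate and completes the drawing of $X$.

\medskip\noindent
\textbf{Tameness.}
The collars and the cells of the base case have disjoint interiors. Each has width at least one, so a unit square meets only a bounded number of them. The drawing is tame in each. Each extension of ports is a single family of parallel segments running from a collar to the enclosing cell. Hence the bound for tameness does not grow during the induction.
\end{proof}

\section{Embedding Length Analysis}\label{sec7}

We begin with the thinnest slab.

\begin{theorem}\label{flat}
Every connected plane graph with $n\ge2$ vertices and maximum degree at most four has a faithful drawing in $\Z^2$, contained in a square of side $C\sqrt{n\ln n}$. Consequently every link $\K$ with $Cr(\K)=n$ can be realized in $\Z^2\times\{0,1\}$ inside a box of volume $O(n\ln n)$.
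\end{theorem}

\begin{proof}
Apply Proposition \ref{induction} to the whole tree and an unmarked square, with $L=\ep^{-2}+\ln\mu(Q_0)$. The required area is at most $4A^2L\mu(Q_0)=O(n\ln n)$. The drawing is faithful by Lemma \ref{faithful}, and Lemma \ref{lattice} moves it onto the lattice. For a link, start with the projection of a minimal diagram and restore the crossings.
\end{proof}

If the topology is ignored, this is a grid layout whose area has the order of Leighton's lower bound. For thicker slabs we apply the construction twice, to a coarse graph and to the pieces hidden in its vertices.

\begin{theorem}\label{slab}
Let $Cr(\K)=n\ge16$ and $1\le h\le\ln n/\ln\ln n$. Then $\K$ can be realized in the cubic lattice inside a box of height $h$ whose base is a square of side $C\sqrt{n\ln n}/h$. Hence $L_h(\K)=O((n\ln n)/h)$ and $L(\K)=O(n\ln\ln n)$.
\end{theorem}

\begin{proof}
By Theorem \ref{flat} we may assume that $h$ is large. It is enough to obtain height $Ch$, since we can then replace $h$ by $h/C$. Let $G$ be the projection of a minimal diagram, and put $r=h^4$.

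\smallskip
\emph{The coarse graph.} Starting with the whole tree, apply Lemma \ref{split} until all branches have mass at most $r$. An induction shows that a branch of mass $m>r$ needs at most $2m/(\eta r)-1$ applications. So there are $O(n/r)$ final branches and removed nodes.

Take the connected components of the removed nodes as plates. Each of their blue vertices belongs to the root or the hole of a final branch, and so has degree at most $C\sqrt r=Ch^2$. The edges of these plates form $O(n/r)$ parallel bundles, one for each segment along which a terminal meets another terminal or the outside of the root. At each blue vertex, merge the bundles one at a time, in their order, into the single band of its gate.

Draw each final branch in a square of side $C\sqrt{r\ln r}$, using Proposition \ref{induction} with $L$ of order $\ln r$. Such a square has at most two ports. The plates and squares are joined in the pattern of a tree. So they can be placed in the plane, and joined by their bands, with no crossings outside the squares. By Lemma \ref{faithful} this is a faithful drawing of $G$.

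Regard the squares and the merging points as vertices, and the bundles and bands as edges. We obtain a connected plane graph $G'$ with $O(n/r)$ vertices and maximum degree three. Each edge stands for a flat cable of at most $Ch^2$ strands. Each vertex stands for a tame picture in a square of side $b=Ch^2\sqrt{\ln h}$.

Now draw $G'$ by Proposition \ref{induction}, with $L$ a large multiple of $\ln n$, and move this drawing onto the lattice. It lies in a square of side $C\sqrt{(n/r)\ln n}$, and each vertex has its own square of side at least $\sqrt{\ln n}$. The drawing is faithful. So inserting the cables and pictures, and restoring the crossings, again gives a diagram of $\K$.

\smallskip
\emph{Pleating.} Lift the drawing of $G'$ to two layers and magnify it by $Ch$ in all three directions. It then lies in a box of height $Ch$ whose base has side $C\sqrt{n\ln n}/h$. The edges have disjoint tubes of square cross-section, with side a large multiple of $h$. The vertices have disjoint boxes whose bases have side a large multiple of $h\sqrt{\ln n}$.

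Fix a square wave of height $h$ and constant period in the $xz$-plane. Pleat the strip $\R\times[0,1]$ along this wave, by an embedding that is locally bi-Lipschitz. An interval of length $l\ge h$ then occupies width $Cl/h$ and height $Ch$. The cross-section of a cable, pleated in this way, fits into the cross-section of its tube. Run it along the tube without twisting.

Arrange the picture at a vertex so that its cables leave through the top side, well separated, and start at the same phase of the wave. Lift the picture to $[0,b]^2\times[0,1]$ and pleat it in the $x$-direction. It now lies in a box of dimensions $(Cb/h)\times b\times Ch$, and its cables leave one end with the same pleated cross-section as in the tubes.

Fold this long box back and forth horizontally. It then fits over a square of side
\[
Cb/\sqrt h=Ch\sqrt{h\ln h}\le Ch\sqrt{\ln n}.
\]
So it fits into the box of its vertex, with room to connect its cables to their tubes in the correct cyclic order.

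All the bends are locally bi-Lipschitz and can be made piecewise linear, so the resulting link is tame. Unfolding the boxes and flattening the pleats, simultaneously along all boxes and tubes, is an isotopy to the diagram above. The link therefore has type $\K$, and Lemma \ref{lattice} finishes the proof.
\end{proof}

We turn to the lower bound. We use a version of Leighton's tree of meshes \cite{Lt}. Links modeled on this graph were proposed in \cite{CKS}.

The graph $T_k$ consists of $4^{k-i}$ square grids with $2^i\times2^i$ vertices at each level $i=0,\dots,k$, arranged as a complete tree with four children per node. The top rows of the four children of a grid are joined by matchings to the four halves of its left and right columns. This is a planar graph of maximum degree four. We call the $4^k$ vertices of level zero its \emph{tips}.

Let $\K_k$ be the link with one ring for each vertex of $T_k$, in which the rings of adjacent vertices form a clasp with two crossings. By linking numbers, $\K_k$ is non-split and its crossing number is twice the number of edges of $T_k$. This is of order $k4^k$.

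\begin{theorem}\label{lower}
Let $n=Cr(\K_k)$. For every $h\ge1$,
\[
L_h(\K_k)\ge c\,n\Big(1+\frac{\ln n}{h}\Big).
\]
The same bound holds for ropes of unit thickness in a slab of height $h$.
\end{theorem}

\begin{proof}
The link has at least $cn$ components, so its length is at least $cn$. We may therefore assume that $k$ is large and $h\le k$.

Project a realization to the plane. The length lying over a disc of radius $\rho\ge1$ is at most $Ch\rho^2$. Mark a point on each projected ring. Linked rings have intersecting projections. So each edge of $T_k$ gives a path between two marked points, which we call a wire, and each ring carries at most four wires.

For $j<k$, let $\rho_j$ be the largest radius such that every open disc of that radius contains the marked points of at most $4^j$ tips. Some closed disc of radius $\rho_j$ contains more. A unit disc contains at most $Ch$ marked points, so $\rho_j\ge1$ when $4^j\ge Ch$. Put
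\[
\sigma_j=\rho_j/2^j,\qquad S_J=\sum_{j\le J}\sigma_j .
\]

From each tip $x$, choose a random path up to the top row of its ancestor grid at level $j+1$. In each grid, the path follows a row to a uniformly random column and then follows that column to the top. Its endpoint is uniformly distributed. We can therefore continue it by the reverse of such a path, down to a uniformly random tip of the same subtree.

Assign to level $i$ the edges of the grids of level $i$, and the edges joining these grids to their children. Summed over all $x$, the expected number of uses of an edge of level $i\le j+1$ is at most $C2^i$. With probability at least $3/4$, the path from $x$ ends at distance at least $\rho_j$ from $x$ in the plane.

Let $Y$ be a set of tips, let $J<k$, and let $U$ contain the $\rho_J$-neighborhood of their marked points. Let $W_i$ be the length in $U$ of the wires of level $i$. For $j\le J$ the paths give
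\[
\tfrac34|Y|\rho_j\le C\sum_{i\le j+1}2^iW_i .
\]
Dividing by $2^j$ and summing over $j$, we obtain
\begin{equation}\label{flow}
|Y|\,S_J\le C\sum_iW_i .
\end{equation}

Suppose that $4^J\ge Ch$. Take for $Y$ a set of $4^J$ tips in a closed disc of radius $\rho_J$, and for $U$ the concentric disc of twice that radius. Then (\ref{flow}) gives $S_J\le Ch\sigma_J^2$. Hence
\[
\sqrt{S_J}-\sqrt{S_{J-1}}\ \ge\ \frac{\sigma_J}{2\sqrt{S_J}}\ \ge\ \frac c{\sqrt h}.
\]
Since $h\le k$, this holds for at least $k/2$ values of $J$. Thus $S_{k-1}\ge ck^2/h$.

Finally, apply (\ref{flow}) to all the tips, with $U$ the whole plane. The length of the link is at least $c4^kk^2/h$, which is of order $(n\ln n)/h$.
\end{proof}

The ratios $Cr(\K_{k+1})/Cr(\K_k)$ are bounded. So Theorems \ref{slab} and \ref{lower} together prove (\ref{main}).

Recall that the mosaic number of a link is the least $m$ such that the link has a diagram made of $m\times m$ square tiles, each containing at most two standard arcs \cite{LK}. A diagram in $\Z^2$ is such a mosaic. Conversely, a mosaic gives a link of length $O(m^2)$ in two lattice layers. Theorems \ref{flat} and \ref{lower} therefore have the following consequence.

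\begin{corollary}
The largest mosaic number of a link with at most $n$ crossings is of order $\sqrt{n\ln n}$.
\end{corollary}

\section{Some open questions}\label{sec8}

Our upper bounds apply to all knots and links. The lower bound, however, uses linking numbers to locate the vertices of $T_k$ in an arbitrary realization.

\begin{question}
Is there an infinite family of knots with $L_1(\K)\ge c\,Cr(\K)\ln Cr(\K)$?
\end{question}

By Theorem \ref{lower}, a linear bound on the length needs a slab of height at least of order $\ln n$. Theorem \ref{slab} comes within a factor $\ln\ln n$ of showing that this height is enough.

\begin{question}
Does (\ref{main}) remain true for all $h\le\ln n$?
\end{question}

Finally, (\ref{main}) concerns only the worst case. The links $\K_k$ need the logarithm in a thin slab, whereas square pieces of chain mail do not.

\begin{question}
Can $L_1(\K)$ be determined, up to a constant factor, from a reduced diagram of a prime alternating link $\K$?
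\end{question}

\end{document}
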